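# Global well-posedness for non-integrable defocusing Schrödinger equations on the line with non-decaying data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $iu_t+u_{xx}=|u|^{p-1}u$ on $\mathbb R$ is globally well posed for every odd $p\ge3$ and all data in $C_b^\infty(\mathbb R)$. The solution and its derivatives grow at most polynomially in time. No decay, smallness, periodicity or integrability is used. The theorem covers all Hamiltonian systems with a coercive polynomial potential, and all data of uniformly locally finite energy. The proof rests on an almost conservation law for the energy below frequency $N$ on windows of length $N$.

## 1. Introduction

We study

$$iu_t+u_{xx}=f(u),\qquad u(0)=u_0,\qquad u:\mathbb R\times\mathbb R\to\mathbb C^n. \tag{1.1}$$

Here $f=\partial F/\partial\bar z$, and $F$ is a real polynomial on $\mathbb C^n=\mathbb R^{2n}$ of degree $m=p+1\ge4$ with

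$$F(z)\ge c|z|^m-C,\qquad c>0. \tag{1.2}$$

Examples are $f(u)=|u|^{p-1}u$ for odd $p$, the cubic–quintic nonlinearity $|u|^4u\pm|u|^2u$, and repulsive coupled Gross–Pitaevskii systems.

Data such as $\cos x+\cos\sqrt2x$ have infinite mass and energy, and the equation has infinite speed of propagation. The problem is whether energy arriving from far away can produce a singularity in finite time.

### Previous results

- **Local theory.** Zhao [Z] proved local well-posedness for polynomial nonlinearities in the spaces $X^s$ defined below, for $s>\frac12$.
- **Model equations.** Dodson, Soffer and Spencer [DSS] studied the global problem for bounded data. They solved it on the lattice and for a regularized nonlinearity.
- **The integrable cubic equation.** Kotani, Wang, Xu and Zhang [KWXZ] proved global well-posedness for both signs in the modulation space $M^5_{\infty,1}$, and hence in $C_b^\infty$. Klaus [K] proved it for the defocusing sign in $M_{\infty,1}\supset C_b^2$. Both proofs rely on the Lax pair.
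- **Higher powers.** Global results were known for data with special structure. These include periodic data, perturbations of constants [Zh], and a class of limit periodic data (Oh [O]). They also include $H^1(\mathbb R)+H^{5/2+}(\mathbb T)$ (Klaus–Kunstmann [KK]) and almost every Gibbs datum for $p\le5$ (Bourgain [B], Bringmann–Staffilani [BS]).

To our knowledge, global existence for general smooth bounded data was open for every odd $p\ge5$, even for large quasi-periodic data.

### Results

Let $P_N$, $N=1,2,4,\dots$, be the Littlewood–Paley projections. Zhao's space $X^s$, written $\ell^\infty H^s$ in [Z], has the norm

$$\|g\|_{X^s}^2=\sum_N N^{2s}\sup_{|I|=N}\|P_Ng\|_{L^2(I)}^2,$$

where $I$ ranges over intervals.

**Theorem 1.** Assume (1.2), and let $s\ge s_F:=\frac12-\frac1{24m^4}$. For every $u_0\in X^s$, equation (1.1) has a global solution $u\in C(\mathbb R;X^s)$ with the following properties.

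1. There is $C=C(F,s)$ such that $\|u(t)\|_{X^s}\le C(1+|t|+\|u_0\|_{X^s})^C$ for all $t$.
2. For each $T$, the map $u_0\mapsto u$ is Lipschitz from bounded subsets of $X^s$ to $C([-T,T];X^s)$.
3. If $s>\frac12$, the solution is unique in $C(\mathbb R;X^s)$. In general, it is the unique solution lying in the space $S^s(J)$ of Section 3 for every compact interval $J$.

**Corollary 2.**

1. Every $u_0\in C_b^\infty$ generates a unique solution $u\in C(\mathbb R;C_b^\infty)$. For every $k\ge0$,
$$\|u(t)\|_{C_b^k}\le C_k\big(1+|t|+\|u_0\|_{C_b^{k+2}}\big)^{C_k}.$$
2. Theorem 1 applies, for $s_F\le s<\frac12$, to every $u_0$ with $\sup_y\int_y^{y+1}(|u_0'|^2+|u_0|^2)\,dx<\infty$.
3. If $s>\frac12$ and $u_0\in X^s$ is Bohr almost periodic, then so is $u(t)$ for every $t$, with the same frequency module.

The main new content is the treatment of non-integrable equations. For the scalar defocusing cubic equation, our class of data and that of [K] do not contain one another; ours includes unbounded functions. We do not treat focusing equations, and the exponents are not optimized.

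### Method

The key idea of [Z], which builds on [MMT], is to measure frequency $N$ on windows of length $N$, the distance it travels in unit time. We apply this idea to the nonlinear energy. We show that, for all large $N$ simultaneously, the energy of $P_{\le N}u$ in each window of length $N$ stays below $N^{1+\varepsilon}$.

The choice of window makes the energy flux harmless. The difficulty is the transfer of energy across frequency $N$. The energy in a window may concentrate, so the potential $|u|^{p-1}$ can be as large as a power of $N$.

Fast waves, however, cross such concentrations quickly. We quantify this by an interaction Morawetz estimate between high-frequency mass and low-frequency energy. Since $|u|^{p-1}$ is bounded by a power $\theta<1$ of the energy density, this estimate improves itself under iteration. Finitely many iterations remove almost all of the loss.

Several ingredients have precedents. Local energies on large windows appear in [DF, DSS], and frequency-truncated energies in the I-method [CKSTT]. Bilinear virial identities are developed in [PV], and induction on frequency in [D]. For decaying data, Su and Zhao [SZ] combine interaction estimates with induction on frequency, and Wang [W] uses the low-frequency energy density in such an estimate on $\mathbb R^2$. The versions we need are proved below.

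## 2. Preliminaries

Adding a constant to $F$, we assume $F(z)\sim\langle z\rangle^m$. Set

$$e(w)=|w_x|^2+F(w),\qquad \mathcal L=i\partial_t+\partial_x^2,$$

$$\kappa=\frac2m,\qquad\theta=1-\kappa=\frac{p-1}m,\qquad\varepsilon=\frac1{6m^4},\qquad\delta=\frac1{2m^2},\qquad s_0=\frac12-\varepsilon .$$

Thus $s_F=\frac12-\frac\varepsilon4$. Implicit constants depend only on $F$ and the fixed cutoffs, and on $s$ where it occurs.

For vectors we write $\bar\zeta\eta=\sum_j\bar\zeta_j\eta_j$. Then $dF(z)\zeta=2\operatorname{Re}(\bar\zeta f(z))$. The real-linear derivative $f'(z)$ is symmetric for the inner product $\operatorname{Re}(\bar\zeta\eta)$.

**Projections.** The letters $M,N$ denote dyadic integers. Fix a real even $\psi\in C_c^\infty(-2,2)$ equal to $1$ near $[-1,1]$. Let $P_{\le N}$ have symbol $\psi(\xi/N)$. Put $P_{>N}=1-P_{\le N}$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. For $N\ge2$, let $P_N^\pm$ be the part of $P_N$ with $\pm\xi>0$. We write $u_N=P_Nu$, and similarly $u_{\le N}$ and $u_{>N}$. For a kernel $K$, put $K_{(N)}(x)=NK(Nx)$.

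**Local norms.** For a time interval $J$, define

$$\|g\|_{q,L}=\sup_{|I|=L}\|g\|_{L^q(I)},\qquad [g]_{q,L}=\sup_{|I|=L}\|g\|_{L^q(J\times I)}.$$

Both norms are translation invariant, so convolution in $x$ with an $L^1$ kernel is bounded on them. Both satisfy

$$\|g\|_{q,L}\le\|g\|_{q,L'}\lesssim(L'/L)^{1/q}\|g\|_{q,L}\qquad(L\le L'). \tag{2.1}$$

If $|K|\lesssim\langle x\rangle^{-2}$, then $|K_{(N)}|*|g|\lesssim N\|g\|_{1,1}$. Hence, if $\operatorname{supp}\hat g\subset[-2N,2N]$,

$$\|g\|_{q,L}\lesssim N^{\frac12-\frac1q}\|g\|_{2,L}\qquad(2\le q\le\infty,\ L\ge1). \tag{2.2}$$

In particular $\|g\|_{m,1}\lesssim\|g\|_{X^{s_0}}$, so $f(g)$ is defined for $g\in X^{s_0}$.

**Weights.** Fix $\varphi>0$ with

$$\varphi\sim\langle x\rangle^{-2},\qquad|\varphi'|+|\varphi''|\lesssim\varphi,\qquad\operatorname{supp}\hat\varphi\subset[-\tfrac18,\tfrac18].$$

For example, take $\varphi=|\eta|^2*\langle\cdot\rangle^{-2}$ with $0\ne\hat\eta\in C_c^\infty(-\frac1{16},\frac1{16})$. Note that $\varphi*\varphi\lesssim\varphi$. The windows $\chi_{L,y}(x)=\varphi((x-y)/L)$ satisfy

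$$\sup_y\int\chi_{L,y}^k|g|^q\,dx\sim\|g\|_{q,L}^q\qquad(k\ge1\text{ fixed}), \tag{2.3}$$

and likewise for $[g]_{q,L}$.

Call $\nu>0$ *$N$-moderate* if $\nu(x)\lesssim\langle Nz\rangle^k\nu(x-z)$ for all $x,z$ and some fixed $k$. The windows with $L\ge1$ are $N$-moderate with $k=2$. So is $\varphi_{(N)}*g$ for any $g>0$. Products and positive powers of moderate functions are moderate.

For such $\nu$ and Schwartz $K$, Young's inequality gives $\|\nu(K_{(N)}*g)\|_2\lesssim\|\nu g\|_2$. Therefore

$$\|\nu\,\partial_xP_Ng\|_2\lesssim N\|\nu P_Ng\|_2, \tag{2.4}$$

and the two sides are comparable when $N\ge2$.

**Free estimates.** Let $\|g\|_V=\|g\|_{L^\infty_tL^2_x}+\|\mathcal Lg\|_{L^1_tL^2_x}$ on $J\times\mathbb R$. We use

$$\|g\|_{L^4_tL^\infty_x}\lesssim\|g\|_V,\qquad\big\||g_1||g_2|\big\|_{L^2_{t,x}}\lesssim d^{-1/2}\|g_1\|_V\|g_2\|_V. \tag{2.5}$$

In the second estimate, the spatial Fourier supports of $g_1,g_2$ lie in fixed sets at distance $d$. For free solutions these are the standard Strichartz and bilinear estimates [T, OT]. The general case follows from Duhamel's formula and Minkowski's inequality.

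## 3. Local theory

For a compact interval $J$, put

$$c_N(u)=\sup_{t\in J}\|u_N(t)\|_{2,N}+|J|^{1/2}[\mathcal Lu_N]_{2,N},$$

$$\|u\|_{S^s}^2=\sum_NN^{2s}c_N(u)^2,\qquad\|G\|_{Y^s}^2=\sum_NN^{2s}[P_NG]_{2,N}^2.$$

Let $S^s(J)$ be the Banach space of $u\in C(J;X^s)$ with $\|u\|_{S^s}<\infty$.

**Lemma 3.** Let $|J|\le1$, $t_0\in J$ and $s\ge s_0$. For $u_0\in X^s$ and $G\in Y^s$, the problem $\mathcal Lu=G$, $u(t_0)=u_0$ has a unique solution in $S^s$, and

$$\|u\|_{S^s}\lesssim\|u_0\|_{X^s}+|J|^{1/2}\|G\|_{Y^s}. \tag{3.1}$$

Moreover, for all $u,v\in S^s$,

$$\|f(u)\|_{Y^s}\lesssim(1+\|u\|_{S^{s_0}})^{p-1}(1+\|u\|_{S^s}), \tag{3.2}$$

$$\|f(u)-f(v)\|_{Y^s}\lesssim(1+\|u\|_{S^s}+\|v\|_{S^s})^{p-1}\|u-v\|_{S^s}. \tag{3.3}$$

*Proof.* On each dyadic block the propagator acts by a Schwartz kernel, so Duhamel's formula defines a bounded function $u_N$. For $\chi=\chi_{L,y}$ with $L\ge N$, (2.4) gives

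$$\|\mathcal L(\chi u_N)-\chi\mathcal Lu_N\|_2=\|2\chi'\partial_xu_N+\chi''u_N\|_2\lesssim\|\chi u_N\|_2. \tag{3.4}$$

Take $L=N$. The $L^2$ energy inequality and Gronwall's lemma give (3.1) and uniqueness. Each $u_N$ is continuous in $\|\cdot\|_{2,N}$ because $[\partial_tu_N]_{2,N}<\infty$. Hence $u\in C(J;X^s)$ by dominated convergence.

For any $u\in S^s$, (3.4) and (2.1) also give $\|\chi_{L,y}u_N\|_V\lesssim(L/N)^{1/2}c_N(u)$. We claim that

$$\big[\,|u_{N_1}||v_{N_2}|\,\big]_{2,N_1}\lesssim c_{N_1}(u)\,c_{N_2}(v)\qquad(N_1\ge N_2). \tag{3.5}$$

Multiply each factor by $\chi_{N_1,y}$. If $N_1\le8N_2$, put one factor in $L^4_tL^\infty_x$ and the other in $L^\infty_tL^2_x$. If $N_1\ge16N_2$, the Fourier supports are at distance at least $N_1/4$. The bilinear estimate then gives (3.5) with the factor $N_1^{-1/2}(N_1/N_2)^{1/2}\le1$.

Now consider a product of scalar functions $u^1,\dots,u^k$ or their conjugates, with $2\le k\le p$. Decompose each factor dyadically and order the frequencies as $N_1\ge\dots\ge N_k$. The projection $P_N$ of such a term vanishes unless $N\le4pN_1$. In that case, (3.5) and (2.2) bound its $[\cdot]_{2,N}$ norm by a constant times

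$$c_{N_1}(u^1)\,c_{N_2}(u^2)\prod_{j\ge3}N_j^{1/2}c_{N_j}(u^j).$$

The sum over $N_2\ge\dots\ge N_k$ is $\lesssim c_{N_1}(u^1)\prod_{j\ge2}\|u^j\|_{S^{s_0}}$, because $\sum_{N_2}N_2^{-s_0+(p-2)\varepsilon}<\infty$. Since $s>0$, Young's inequality for the sum over $N_1\ge N/(4p)$ bounds the $Y^s$ norm of the product by

$$C\sum_j\|u^j\|_{S^s}\prod_{i\ne j}\|u^i\|_{S^{s_0}}.$$

Constant and linear terms are immediate. This proves (3.2) and (3.3). ∎

**Proposition 4.** Let $s\ge s_0$ and $u_0\in X^s$.

1. There is a solution in $S^s([0,\tau])$, where $\tau>0$ depends only on $F$, $s$ and an upper bound for $\|u_0\|_{X^{s_0}}$.
2. Solutions are unique in $S^{s_0}(J)$ on every compact interval $J\ni0$.
3. On each ball of $X^s$, the solution map into $S^s([0,\tau'])$ is Lipschitz, for some $\tau'>0$ depending on the radius.

*Proof.* By Lemma 3, Picard iteration is a contraction on a ball of $S^{s_0}([0,\tau])$ for small $\tau$. After decreasing $\tau$ as permitted, (3.1) and (3.2) show that the iterates satisfy

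$$\|u^{(j+1)}\|_{S^s}\le C(1+\|u_0\|_{X^s})+\tfrac12\|u^{(j)}\|_{S^s}.$$

So the limit lies in $S^s$ by Fatou's lemma. The other assertions follow from (3.1) and (3.3) on short intervals. ∎

We call a solution on a compact interval $J$ *smooth* if it lies in $C(J;X^s)$ for all $s$. All its space-time derivatives are then bounded on $J\times\mathbb R$. By Proposition 4, data in $\bigcap_sX^s$ have a smooth solution, which continues as long as its $X^{s_0}$ norm stays bounded.

## 4. Almost conservation of the local energy

Let $u$ be a smooth solution on $J$. Throughout this section we assume that, for some dyadic $N_*\ge2$,

$$\|e(u_{\le M}(t))\|_{1,M}\le M^{1+\varepsilon}\qquad\text{for all }t\in J\text{ and }M\ge N_*. \tag{H}$$

All constants are independent of $u$, $J$ and $N_*$.

Fix a dyadic $D\ge8p$, and let $\omega(x)=\langle x\rangle^{-4}$. For $N\ge DN_*$, write

$$w=u_{\le N},\qquad\ell=u_{\le N/D},\qquad h=u-\ell,$$

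and define

$$a_N=\varphi_{(N)}*e(w),\qquad\rho_N=\varphi_{(N)}*\langle w\rangle^m,\qquad Z_N=\omega_{(N)}*(|h|^2+|h|^{2p}),$$

$$\Sigma_N=Na_N^{1/2}\rho_N^\theta Z_N.$$

Thus $a_N$ is the mollified energy density, $\rho_N$ is its potential part up to constants, and $Z_N$ measures the high frequencies. We drop the subscript $N$ when it is clear.

**Proposition 5.** There is a dyadic $C_*=C_*(F)$ such that, under (H), the following holds for $N\ge C_*N_*$. There are functions $b_N,\sigma_N$ with

$$\partial_ta_N+\partial_xb_N=\sigma_N,\qquad|b_N|\lesssim Na_N,\qquad|\sigma_N|\lesssim\varphi_{(N)}*\Sigma_N. \tag{4.1}$$

If $|J|\le1$, then also

$$[\Sigma_N]_{1,N}\lesssim N^{1-\delta}. \tag{4.2}$$

The proof has five steps. Steps 1 and 2 hold for all $N\ge DN_*$ and any $J$. In Steps 3–5 we assume $|J|\le1$.

### Step 1. Fixed-time bounds

We have $u_M=P_Mu_{\le2M}$, so $\|u_M\|_{2,M}\lesssim M^{-1}\|\partial_xu_{\le2M}\|_{2,M}$. By (H) and (2.2),

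$$\|u_M\|_{q,M}\lesssim M^{-\frac1q+\frac\varepsilon2}\qquad(M\ge N_*,\ 2\le q\le\infty). \tag{4.3}$$

Summing over $M>N/D$ for $q=2$ and $q=2p$ gives

$$\|Z_N\|_{1,N}\lesssim N^{-1+p\varepsilon},\qquad Z_N\lesssim N^{p\varepsilon}. \tag{4.4}$$

Directly from (H),

$$\|a_N\|_{1,N}\lesssim N^{1+\varepsilon},\qquad1\lesssim\rho_N\lesssim a_N\lesssim N^{2+\varepsilon},\qquad\rho_N^\theta\lesssim N^{2-2\kappa+\varepsilon}\le N^{2-\kappa}. \tag{4.5}$$

### Step 2. Pointwise bounds and proof of (4.1)

The functions $a$ and $\rho$ are $N$-moderate. Each of $\ell$, $w$ and $N^{-1}w_x$ has the form $K_{(N)}*w$ with a fixed Schwartz $K$. Hölder's inequality therefore gives

$$\langle\ell\rangle^m\lesssim\rho,\qquad|\ell_x|+|w_x|+N^{-1}|w_{xx}|\lesssim a^{1/2}. \tag{4.6}$$

If $K$ is Schwartz and $\nu$ is $N$-moderate, then $|K_{(N)}|*(\nu|h|^j)\lesssim\nu\,(\omega_{(N)}*|h|^j)$. Hence

$$|K_{(N)}|*(\nu|h|^j)\lesssim\begin{cases}\nu Z^{1/2},&1\le j\le p,\\ \nu Z,&2\le j\le2p.\end{cases} \tag{4.7}$$

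Expand $f(\ell+\zeta)=f(\ell)+f'(\ell)\zeta+R(\ell,\zeta)$. By (4.6),

$$|f'(\ell)|+|f''(\ell)|\lesssim\rho^\theta,\qquad|R(\ell,\zeta)|\lesssim\rho^\theta(|\zeta|^2+|\zeta|^p). \tag{4.8}$$

Since $D\ge8p$, the functions $\ell$, $f(\ell)$ and $f'(\ell)$ have Fourier support in $[-N/4,N/4]$.

Let $Q$ be one of $P_N$, $P_N^\pm$ or $P_{>N/4}P_{\le N}$, possibly composed with a fixed power of $N^{-1}\partial_x$. Then $Q\ell=Qf(\ell)=0$. So (4.7), (4.8), the equation and (4.5) give

$$|Qu|\lesssim Z^{1/2},\qquad|Qf(u)|\lesssim\rho^\theta Z^{1/2},\qquad|Qu_t|\lesssim N^2Z^{1/2}. \tag{4.9}$$

Next, $|f(u)|\lesssim\rho^{p/m}+|h|^p$ and $\rho^{p/m}=\rho^{1/2}\rho^{\theta/2}$. By (4.4)–(4.7),

$$|w_t|\le|w_{xx}|+|P_{\le N}f(u)|\lesssim Na^{1/2}+\rho^{1/2}\rho^{\theta/2}+Z^{1/2}\lesssim Na^{1/2}. \tag{4.10}$$

Let $P$ be $P_{\le N}$ or $P_N$. Its kernel $K_{(N)}$ is real, and

$$[P,f'(\ell)]h(x)=\int K_{(N)}(z)\big(f'(\ell(x-z))-f'(\ell(x))\big)h(x-z)\,dz.$$

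By (4.6), (4.8) and moderation, the difference in the integrand is $O\big(|z|\langle Nz\rangle^3(a^{1/2}\rho^\theta)(x)\big)$. Using (4.7), and $|Ph|^j\lesssim|K_{(N)}|*|h|^j$, we obtain

$$|[P,f'(\ell)]h|\lesssim N^{-1}a^{1/2}\rho^\theta Z^{1/2},\qquad|PR(\ell,h)|+|R(\ell,Ph)|\lesssim\rho^\theta Z. \tag{4.11}$$

Since $w=\ell+P_{\le N}h$, we have $\mathcal Lw=f(w)+r_1+r_2$, where

$$r_1=[P_{\le N},f'(\ell)]h,\qquad r_2=P_{\le N}R(\ell,h)-R(\ell,P_{\le N}h).$$

Using $f(w)-w_{xx}=iw_t-r_1-r_2$, we compute

$$\partial_te(w)=2\partial_x\operatorname{Re}(\bar w_xw_t)-2\operatorname{Re}\big(\bar w_t(r_1+r_2)\big). \tag{4.12}$$

Convolve with $\varphi_{(N)}$ and set $b_N=-2\varphi_{(N)}*\operatorname{Re}(\bar w_xw_t)$. Then $|b_N|\lesssim N\varphi_{(N)}*a\lesssim Na$, by (4.6) and (4.10).

The identity $r_1=f'(\ell)P_{>N}h-P_{>N}(f'(\ell)h)$ shows that $r_1$ has Fourier support in $|\xi|\ge3N/4$. Thus $\overline{P_{\le N/4}w_t}\,r_1$ has Fourier support in $|\xi|\ge N/4$, and convolution with $\varphi_{(N)}$ annihilates it. The source is therefore

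$$\sigma_N=-2\varphi_{(N)}*\operatorname{Re}\big(\overline{P_{>N/4}w_t}\,r_1+\bar w_tr_2\big).$$

By (4.9)–(4.11), both products are $O(\Sigma_N)$. This proves (4.1).

We record one more consequence of (4.3) and (4.9). Let $M\ge DN_*$, and let $g=\chi_{M,y}Qu$ with $Q\in\{P_M,P_M^\pm\}$. Then

$$\|g\|_2^2\lesssim M^{-1+\varepsilon},\qquad|g|\lesssim\chi_{M,y}Z_M^{1/2},\qquad|\mathcal Lg|\lesssim\chi_{M,y}\rho_M^\theta Z_M^{1/2}. \tag{4.13}$$

The last bound uses $|\chi_{M,y}'|\lesssim M^{-1}\chi_{M,y}$ to absorb the derivative in the commutator.

### Step 3. An interaction estimate

Put $W(N)=[\rho_N^\theta Z_N]_{1,N}$.

**Lemma 6.** There is a dyadic $C_0=C_0(F)$ such that, for $N\ge DN_*$ and $M\ge C_0N$,

$$[\rho_N|u_M|^2]_{1,N}\lesssim\frac{N^{1+\varepsilon}}M\Big(W(M)+M^{-1+\varepsilon}\big(1+NW(N)\big)\Big). \tag{4.14}$$

*Proof.* Fix $y$ and a sign. Set

$$\chi=\chi_{N,y},\qquad A=\chi a_N,\qquad\Theta(t,x)=\int_{-\infty}^xA(t,x')\,dx',\qquad g=\chi_{M,y}P_M^\pm u.$$

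By (4.1), $A_t+(\chi b_N)_x=E$, where $E=\chi\sigma_N+\chi'b_N$. By (4.1) and (4.5),

$$0\le\Theta\lesssim N^{1+\varepsilon},\qquad\|E\|_{L^1(J\times\mathbb R)}\lesssim N^{1+\varepsilon}\big(1+NW(N)\big). \tag{4.15}$$

We have $\partial_t|g|^2=-2\partial_x\operatorname{Im}(\bar gg_x)+2\operatorname{Im}(\bar g\mathcal Lg)$. Therefore

$$\frac d{dt}\int\Theta|g|^2=2\int A\operatorname{Im}(\bar gg_x)-\int\chi b_N|g|^2+\int\Big(\int_{-\infty}^xE\Big)|g|^2+2\int\Theta\operatorname{Im}(\bar g\mathcal Lg). \tag{4.16}$$

We show that the first term has a sign. The Fourier support of $g$ lies in $M/4<\pm\xi<4M$. Choose $0\le\mu\in C_c^\infty$ with $\mu(\xi)=\xi-\frac18$ on $[\frac14,4]$. Let $B$ be the nonnegative operator with symbol $\mu(\pm\xi/M)$. Then $\mp ig_x=M(\frac18+B)g$.

The function $\alpha=A^{1/2}$ is $N$-moderate and satisfies $|\alpha_x|\lesssim N\alpha$. Hence

$$|\alpha(x)-\alpha(x-z)|\lesssim N|z|\langle Nz\rangle^2\alpha(x-z).$$

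Young's inequality gives $\|[\alpha,B]g\|_2\lesssim(N/M)\|\alpha g\|_2$. Since $B\ge0$, it follows that

$$\pm\int A\operatorname{Im}(\bar gg_x)=M\operatorname{Re}\big\langle\alpha g,\alpha(\tfrac18+B)g\big\rangle\ge\Big(\frac M8-CN\Big)\int A|g|^2.$$

Also $|\chi b_N|\lesssim NA$. For $C_0$ large, integrating (4.16) over $J$ thus gives

$$M\iint A|g|^2\lesssim\big(\|\Theta\|_\infty+\|E\|_{L^1_{t,x}}\big)\|g\|_{L^\infty_tL^2_x}^2+\|\Theta\|_\infty\iint|g||\mathcal Lg|.$$

By (4.13), $\|g\|_2^2\lesssim M^{-1+\varepsilon}$ and $\iint|g||\mathcal Lg|\lesssim W(M)$. Both windows are $\gtrsim1$ on $|x-y|\le N$, and $\rho_N\lesssim a_N$. Insert (4.15), add the two signs, and take the supremum over $y$. ∎

### Step 4. Self-improvement

We claim that, for $N$ at least a fixed multiple of $N_*$,

$$[\rho_NZ_N]_{1,N}\lesssim N^{-1+2m^2\varepsilon}. \tag{4.17}$$

Call $\gamma\in[0,2-\kappa]$ *admissible* if there is $C=C(F,\gamma)$ such that (H) implies $W(M)\le CM^{-1+\gamma}$ for all $M\ge CN_*$. By (4.4) and (4.5),

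$$W(M)\lesssim M^{-1+(2-2\kappa+m\varepsilon)}.$$

Since $m\varepsilon<\kappa$, the exponent $\gamma_0=2-\kappa$ is admissible.

Let $\gamma$ be admissible, and let $N$ be at least a sufficiently large multiple of $N_*$. For $M\ge C_0N$, Lemma 6 gives

$$[\rho_N|u_M|^2]_{1,N}\lesssim NM^{-2+\gamma+2\varepsilon}.$$

Since $\|u_M\|_\infty\lesssim M^{\varepsilon/2}$, we deduce

$$[\rho_N|u_M|^q]_{1,N}\lesssim NM^{-2+\gamma+m\varepsilon}\qquad(q=2,\,2p).$$

The exponent of $M$ is at most $-\kappa+m\varepsilon<0$. So we can sum over $M>C_0N$ by Minkowski's inequality in $L^q(\rho_N\,dx\,dt)$, obtaining

$$[\rho_N|u_{>C_0N}|^q]_{1,N}\lesssim N^{-1+\gamma+m\varepsilon}\qquad(q=2,\,2p).$$

Put $N'=C_0DN$. The function $h$ associated with $N'$ is exactly $u_{>C_0N}$. We have $\rho_N(x)\lesssim\langle Nz\rangle^2\rho_N(x-z)$ and $\langle z\rangle^2\omega(z)\in L^1$. Hence

$$[\rho_NZ_{N'}]_{1,N'}\lesssim N^{-1+\gamma+m\varepsilon}.$$

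By (4.3), $|u_{\le N'}-u_{\le N}|\lesssim N^{\varepsilon/2}$. Also $\varphi_{(N')}\sim\varphi_{(N)}$. Thus $\rho_{N'}\lesssim N^{m\varepsilon/2}\rho_N$, and

$$[\rho_{N'}Z_{N'}]_{1,N'}\lesssim(N')^{-1+\gamma+2m\varepsilon}. \tag{4.18}$$

Hölder's inequality and (4.4) now give

$$W(N')\le[\rho_{N'}Z_{N'}]_{1,N'}^\theta\,[Z_{N'}]_{1,N'}^{1-\theta}\lesssim(N')^{-1+\theta\gamma+2m\varepsilon}.$$

So $\theta\gamma+2m\varepsilon$ is admissible.

The sequence $\gamma_{j+1}=\theta\gamma_j+2m\varepsilon$ decreases to $2m\varepsilon/\kappa=m^2\varepsilon$. Since $m\ge4$, after a number of steps depending only on $m$ we have $\gamma_j+2m\varepsilon\le2m^2\varepsilon$. Then (4.18) gives (4.17).

### Step 5. A dispersive gain and proof of (4.2)

Let $M\ge DN_*$ and $g=\chi_{M,y}u_M$. By (4.13), (4.4) and (4.5), at each time

$$\|g\|_2\lesssim M^{-\frac12+\frac\varepsilon2},\qquad\|\mathcal Lg\|_2\lesssim M^{2-2\kappa+\varepsilon}M^{-\frac12+\frac{p\varepsilon}2}\le M^{2-\kappa}M^{-\frac12+\frac\varepsilon2}.$$

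Split $J$ into $O(M^{2-\kappa})$ intervals of length at most $M^{\kappa-2}$. On each of them $\|g\|_V\lesssim M^{-1/2+\varepsilon/2}$. By (2.5),

$$\int_J\|g\|_\infty^4\,dt\lesssim M^{-\kappa+2\varepsilon}.$$

Consequently

$$\iint|g|^4\le\|g\|_{L^\infty_tL^2_x}^2\int_J\|g\|_\infty^2\,dt\lesssim M^{-1-\frac\kappa2+2\varepsilon}.$$

Using $\|u_M\|_\infty\lesssim M^{\varepsilon/2}$ again, we get $[u_M]_{q,M}^q\lesssim M^{-1-\kappa/2+2p\varepsilon}$ for $q=4$ and $q=4p$. For $N\ge D^2N_*$, summing over $M>N/D$ gives

$$[Z_N]_{2,N}^2\lesssim[h]_{4,N}^4+[h]_{4p,N}^{4p}\lesssim N^{-1-\frac\kappa2+2p\varepsilon}. \tag{4.19}$$

Choose $C_*$ so that (4.17) and (4.19) hold for $N\ge C_*N_*$. Together with (4.5), they give

$$[a^{1/2}\rho Z]_{1,N}\lesssim N^{3m^2\varepsilon},\qquad[a^{1/2}Z]_{1,N}\le[a]_{1,N}^{1/2}[Z]_{2,N}\lesssim N^{-\frac\kappa4+m\varepsilon}.$$

By Hölder's inequality,

$$[\Sigma_N]_{1,N}\le N\,[a^{1/2}\rho Z]_{1,N}^\theta\,[a^{1/2}Z]_{1,N}^\kappa\lesssim N^{1-\frac{\kappa^2}4+3m^2\varepsilon}=N^{1-\delta}.$$

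This completes the proof of Proposition 5. ∎

## 5. The a priori bound

**Proposition 7.** Let $s\ge s_F$ and $T\ge1$. Let $u$ be a smooth solution on $J=[0,T']$, with $T'\le T$. Put $\Lambda=1+T+\|u_0\|_{X^s}$. Then

$$\sup_{t\in J}\|u(t)\|_{X^s}\le C\Lambda^C,\qquad C=C(F,s).$$

*Proof.* **(a) Propagation of (H).** By (2.1),

$$\|\partial_xP_{\le N}u_0\|_{2,N}\lesssim\sum_{M\le N}(N/M)^{1/2}M^{1-s_F}\Lambda\lesssim\Lambda N^{\frac12+\frac\varepsilon4}.$$

Also $\|P_{\le N}u_0\|_{m,1}\lesssim\Lambda$. Hence, for all $N$,

$$\|e(P_{\le N}u_0)\|_{1,N}\lesssim\Lambda^mN^{1+\varepsilon/2}. \tag{5.1}$$

Suppose (H) holds on $[0,t_1]\subset J$ for some $N_*$. Let $N\ge C_*N_*$, and take the window $\chi=\chi_{NT,y}$. By (4.1),

$$\frac d{dt}\int\chi a_N\le\frac CT\int\chi a_N+\int\chi|\sigma_N|.$$

Apply (4.2) on $O(T)$ time intervals of length at most one. With (2.1) and (2.3), this gives

$$\int_0^{t_1}\!\!\int\chi|\sigma_N|\lesssim T^2N^{1-\delta}.$$

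By (5.1), $\int\chi a_N(0)\lesssim T\Lambda^mN^{1+\varepsilon/2}$. Moreover $\int\chi\,e(u_{\le N})\lesssim\int\chi a_N$, because $\chi$ is $N$-moderate. Gronwall's lemma therefore yields

$$\|e(u_{\le N}(t))\|_{1,N}\le C_1\Lambda^{m+2}N^{1+\varepsilon/2}\qquad(0\le t\le t_1). \tag{5.2}$$

For $M<N$ we have $u_{\le M}=P_{\le M}u_{\le N}$. Since $e(w)\sim1+|w_x|^2+|w|^m$, this implies $\|e(u_{\le M})\|_{1,M}\lesssim\|e(u_{\le N})\|_{1,N}$. So, after enlarging $C_1$, (5.2) holds for **all** $N\ge N_*$. The constant $C_1\ge1$ does not depend on $N_*$, and we take it to dominate the constant in (5.1).

Now let $N_*$ be the least dyadic integer with $N_*^{\varepsilon/2}\ge2C_1\Lambda^{m+2}$. Consider

$$\mathcal K(t)=\sup_{M\ge N_*}M^{-1-\varepsilon}\|e(u_{\le M}(t))\|_{1,M}.$$

This function is continuous, because $\partial_te(u_{\le M})$ is bounded uniformly in $M$ for a smooth solution. By (5.1), $\mathcal K(0)\le\frac12$. By (5.2), $\mathcal K\le1$ on $[0,t_1]$ implies $\mathcal K\le\frac12$ there. Hence (H) holds on all of $J$, with $N_*\lesssim\Lambda^C$.

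**(b) A single frequency.** Let $N_1=C_2N_*$, where $C_2\ge C_*$ is a large dyadic constant. For $N\le N_1$, (H) gives

$$\|u_N(t)\|_{2,N}^2\lesssim\|e(u_{\le2N_1})\|_{1,2N_1}\lesssim\Lambda^C. \tag{5.3}$$

Let $N>N_1$ and $v=u_N$. In the notation of Section 4,

$$\mathcal Lv=f'(\ell)v+\tilde r,\qquad\tilde r=[P_N,f'(\ell)]h+P_NR(\ell,h).$$

Put $\tilde e=|v_x|^2+\operatorname{Re}(\bar vf'(\ell)v)$. Since $f'(\ell)$ is symmetric, the computation of (4.12) gives

$$\partial_t\tilde e=2\partial_x\operatorname{Re}(\bar v_xv_t)-2\operatorname{Re}(\bar v_t\tilde r)+\operatorname{Re}\big(\bar v\,\partial_t(f'(\ell))\,v\big).$$

We have $v=w-P_{\le N/2}w$ and $\ell=P_{\le N/D}w$. So (4.10) and moderation give $|v_t|+|\ell_t|\lesssim Na^{1/2}$. By (4.9), $|v|\lesssim Z^{1/2}$ and $|v_t|\lesssim N^2Z^{1/2}$. With (4.8) and (4.11), the last two terms in the identity are $O(\Sigma_N)$.

For the flux, the equation and (4.9) give

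$$|v_x||v_t|\lesssim|v_x||v_{xx}|+N\rho^\theta Z\lesssim|v_x||v_{xx}|+\Sigma_N.$$

Let $\chi=\chi_{NT,y}$. Since $|f'(\ell)|\lesssim N^{2-\kappa}$, (2.4) shows that, for $C_2$ large,

$$\int\chi\tilde e\sim N^2\int\chi|v|^2,\qquad\int\chi|v_x||v_{xx}|\lesssim N\int\chi\tilde e.$$

Thus $\frac d{dt}\int\chi\tilde e\lesssim T^{-1}\int\chi\tilde e+\int\chi\Sigma_N$. By Gronwall's lemma,

$$\sup_{t\in J}\|u_N(t)\|_{2,N}^2\lesssim T\|P_Nu_0\|_{2,N}^2+TN^{-2}[\Sigma_N]_{1,N}. \tag{5.4}$$

Here and below, $[\cdot]$ is taken over all of $J$.

**(c) Raising the regularity.** Suppose that, for some $\beta$,

$$[\Sigma_N]_{1,N}\lesssim\Lambda^CN^{2-2\beta}\qquad(N>N_1). \tag{5.5}$$

Then (5.3) and (5.4) give $\sup_J\|u\|_{X^{s'}}\lesssim\Lambda^{C'}$ for every $s'\le s$ with $s'<\beta$.

By Proposition 5, (5.5) holds with $\beta=\frac12+\frac\delta2$. This proves the proposition when $s\le s_1:=\frac12+\frac\delta4$. When $s>s_1$, it gives a polynomial bound in $X^{s_1}$.

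Suppose we have a polynomial bound in $X^{s'}$, with $s_1\le s'<s$. By (2.1) and (2.2),

$$\|u\|_\infty\lesssim\Lambda^C,\qquad\|\partial_xu_{\le N}\|_\infty\lesssim\Lambda^CN^{1-\delta/4},\qquad\|h\|_{2,N}\lesssim\Lambda^CN^{-s'}.$$

Hence $a_N^{1/2}\rho_N^\theta\lesssim\Lambda^CN^{1-\delta/4}$ and $\|Z_N\|_{1,N}\lesssim\Lambda^CN^{-2s'}$. So (5.5) holds with $\beta=s'+\delta/8$. We may therefore replace $s'$ by $\min(s,s'+\delta/10)$. Finitely many such steps reach $s$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Let $u_0\in X^s$. The data $P_{\le N}u_0$ lie in every $X^{s'}$. They converge to $u_0$ in $X^s$, and their $X^s$ norms are $\lesssim\|u_0\|_{X^s}$. By Propositions 4 and 7, their solutions exist for all $t\ge0$ and obey the bound in assertion 1 uniformly in $N$.

Fix $T$. Because of this uniform bound, the Lipschitz estimate of Proposition 4 can be iterated over a fixed finite partition of $[0,T]$. The approximate solutions are therefore Cauchy in $S^s([0,T])$. By (3.3), their limit solves (1.1), and it inherits the bound. The same iteration proves assertion 2.

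For negative times, note that $\overline{u(-t)}$ solves (1.1) with the potential $F(\bar z)$, which also satisfies (1.2).

Uniqueness in $S^s$ follows from Proposition 4. If $s>\frac12$, then $X^s$ is an algebra [Z]. This also follows from the decomposition in Lemma 3, by placing all but the highest-frequency factor in $L^\infty$. Any solution in $C(J;X^s)$ thus satisfies $[P_Nf(u)]_{2,N}=O(N^{-s})$. It therefore belongs to $S^{s_0}(J)$, where uniqueness holds. ∎

**Proof of Corollary 2.** For $N\ge2$ and $j\ge0$, (2.1) gives

$$\|P_Ng\|_{2,N}\lesssim N^{\frac12-j}\|\partial_x^jg\|_{2,1}.$$

Taking $j=1$ proves assertion 2. Together with (2.2), the same bound gives continuous embeddings $C_b^{k+2}\subset X^{k+1}\subset C_b^k$. These prove assertion 1.

For assertion 3 we use two classical facts [F, Chapters 1 and 4].

- A bounded continuous function is almost periodic if and only if every sequence of its translates has a uniformly convergent subsequence.
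- For almost periodic $g_1,g_2$, the module of $g_2$ is contained in that of $g_1$ if and only if uniform convergence of $g_1(\cdot+y_j)$ always implies uniform convergence of $g_2(\cdot+y_j)$.

Suppose $u_0(\cdot+y_j)$ converges uniformly. The sequence is bounded in $X^s$, and each dyadic block converges in $\|\cdot\|_{2,N}$. So it converges in $X^{s'}$ for $\frac12<s'<s$. By Theorem 1 and translation invariance, $u(t,\cdot+y_j)$ converges in $X^{s'}$, and hence uniformly.

Thus $u(t)$ is almost periodic, with module contained in that of $u_0$. Solving from time $t$ back to time $0$ gives the reverse inclusion. ∎
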